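\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,algorithm,float}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Beyond 1/3 and 1/2: $k$-Submodular Maximization with Individual Size Constraints and Submodular Bipartite Matching}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under individual size constraints, each of the $k$ labels of a $k$-submodular function has its own budget. For monotone objectives, the best known ratio has been the $1/3$ of the greedy algorithm (Ohsaka and Yoshida, 2015). The problem contains monotone submodular maximization over the matchings of a simple bipartite graph, for which the best known ratio has been the $1/2-\eps$ of local search (Lee, Sviridenko and Vondr\'ak, 2010). We pass both barriers with randomized polynomial-time algorithms.

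For submodular bipartite matching we obtain $1/2+\delta$, where $\delta>0$ is an absolute constant. For every monotone $k$-submodular function and all budgets we obtain $14/41-\eps\approx0.3414$. If $k$ is fixed, or if the budgets exceed a constant depending only on $\eps$, we obtain $1/2-\eps$, which is asymptotically tight as $k\to\infty$.

\medskip\noindent\textbf{Keywords:} $k$-submodular maximization; Submodular matching; Approximation algorithms; Randomized rounding.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a ground set $V$ with $n$ elements. A set function $f$ is \emph{submodular} if $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ always holds. In many selection problems a chosen element must also be given a type: a location receives one kind of sensor, or a user receives one advertising topic. Such objectives are modeled by $k$-submodular functions~\cite{HK12}.

\begin{definition}
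Let $(k+1)^V$ be the set of tuples $\mathbf x=(X_1,\dots,X_k)$ of pairwise disjoint subsets of $V$. The $j$-th part of $\mathbf x\sqcap\mathbf y$ is $X_j\cap Y_j$, and the $j$-th part of $\mathbf x\sqcup\mathbf y$ is $(X_j\cup Y_j)\setminus\bigcup_{l\ne j}(X_l\cup Y_l)$. A function $f:(k+1)^V\to\R$ is \emph{$k$-submodular} if
\[
f(\mathbf x)+f(\mathbf y)\ge f(\mathbf x\sqcap\mathbf y)+f(\mathbf x\sqcup\mathbf y)\qquad\text{for all }\mathbf x,\mathbf y .
\]
It is \emph{monotone} if labeling one more element never decreases its value.
\end{definition}

All objectives in this paper are monotone and vanish on the empty labeling. Given integer budgets $B_1,\dots,B_k$, the problem with \emph{individual size constraints} is
\[
\max\{f(\mathbf x):\mathbf x\in(k+1)^V,\ |X_j|\le B_j\text{ for all }j\in[k]\}.
\]

Without constraints, the optimal ratio in the value-oracle model is $k/(2k-1)$ for $k\ge2$. The algorithm is due to Iwata, Tanigawa and Yoshida~\cite{ITY16}, and the matching bound to Chen~\cite{Chen26}. Constraints that involve only the support $\bigcup_jX_j$ cost little more. Greedy algorithms give $1/2$ under a total size or matroid constraint~\cite{OY15,Sak17}. Chen, Chen, Gao, Jiang, Wang and Yang~\cite{CCG26} recently obtained $1/2$ under cardinality and knapsack constraints even for non-monotone functions, and asked about more general constraint families, including matroid intersections.

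Individual size constraints are the basic family that depends on the labels. They form an intersection of two partition matroids on element--label pairs. Ohsaka and Yoshida~\cite{OY15} introduced them and proved that greedy is a $1/3$-approximation. To our knowledge, this ratio has not been improved.

An important special case has its own history. Call $f$ \emph{extendable} if it agrees with a monotone submodular set function on $V\times[k]$. The influence and sensor-placement objectives of~\cite{OY15} are extendable. With unit budgets, the extendable case is exactly \emph{monotone submodular maximization over the matchings of a simple bipartite graph}: the two sides are $V$ and $[k]$, and non-edges have no value. The local search of Lee, Sviridenko and Vondr\'ak~\cite{LSV10} gives $1/2-\eps$ here, and we know of no better guarantee. This leaves the following question.

\emph{Are $1/3$ and $1/2$ the true limits for these two problems?}

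Neither is. Table~\ref{tab} lists our guarantees. All of them hold in expectation, for randomized polynomial-time algorithms with a value oracle.

\begin{table}[t]
\caption{Monotone maximization under individual size constraints.}\label{tab}
\centering
\begin{tabular}{lccc}
\toprule
Setting & Previous & This work & Oracle upper bound\\
\midrule
Submodular bipartite matching & $1/2-\eps$ \cite{LSV10} & $\boldsymbol{1/2+\delta}$ & $1-1/e$ \cite{NW78}\\
Any $k$, any budgets & $1/3$ \cite{OY15} & $\boldsymbol{14/41-\eps}$ & $k/(2k-1)$ \cite{Chen26}\\
Fixed $k$, or large budgets & $1/3$ \cite{OY15} & $\boldsymbol{1/2-\eps}$ & $k/(2k-1)$ \cite{Chen26}\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}[Submodular matching, informal]
There is an absolute constant $\delta>0$ such that monotone submodular maximization over the matchings of a simple bipartite graph has a $(1/2+\delta)$-approximation. The same holds for every extendable function under arbitrary budgets.
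\end{theorem}

\begin{theorem}[Individual size constraints, informal]
For every $\eps>0$, monotone $k$-submodular maximization under individual size constraints has
\begin{enumerate}
\item a $(14/41-\eps)$-approximation for all $k$ and all budgets;
\item a $(1/2-\eps)$-approximation if $k$ is fixed, or if every budget is at least a constant $B_0(\eps)$.
\end{enumerate}
\end{theorem}

The formal statements are Theorems~\ref{thm:matching}, \ref{thm:general} and~\ref{thm:large}. The constant $\delta$ is very small, the matching algorithm has a large constant exponent, and we optimize neither. Only the ratio $1/2-\eps$ is shown to be asymptotically tight.

\subsection{Technical overview}

We split every label into unit slots, so that feasible solutions become matchings between elements and slots. A greedily chosen edge can conflict with two optimal edges, one at each endpoint, and this is the source of the ratio $1/3$. Relaxing and rounding meets the same number. Continuous greedy loses a factor $1/2$, and rounding can lose a further factor $2/3$. For example, on a $4$-cycle let $f$ count how many of the two perfect matchings a set meets. The uniform fractional matching has value $3/2$, while every matching has value at most $1$.

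\medskip\noindent\textbf{Delayed deletion.}
The usual analysis transforms an optimum into the algorithm's solution through hybrid solutions, paying for each optimal edge that it deletes. A hybrid need not be feasible. An optimal edge whose \emph{slot} is taken may therefore stay until its \emph{element} is taken, by which time its marginal value has dropped. To prove such a drop, we sample a matching with Poisson clocks whose rates never change. The effect of one slot on the rest of the process can then be written down explicitly. What remains is an optimal stopping problem, which we bound with a quadratic Bellman function. Online gradient ascent chooses the rates.

\medskip\noindent\textbf{Spread fractional matchings.}
The $4$-cycle is difficult because its edges have large fractional values. We prove that a fractional matching whose entries are at most a small constant $\eta$ can be rounded with loss $\eps$. The rounding proceeds in short rounds. All first-order changes of the multilinear extension cancel, and the only harmful second-order term carries a factor $\eta$. With large budgets, the optimum can itself be spread over the slots, which gives $1/2-\eps$.

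\medskip\noindent\textbf{Spread or overlap.}
For submodular matching we run continuous greedy with every edge capped at $\eta$. If the caps do little harm, rounding yields more than $0.53\,\OPT$. Otherwise the dual variables of the caps form a list of edge weights with total mass $O(\OPT)$ that covers a constant part of the optimum's value. We then run local search a constant number of times, with a small bonus for listed edges that no earlier run has used. The total bonus is bounded. Hence either some run overlaps the optimum in a constant part of its value, or the optimum keeps a bonus that the runs cannot collect. In both cases the local-search inequality gives more than $1/2$.

\subsection{Other related works and organization}

\noindent\textbf{$k$-submodular maximization.}
The hybrid argument comes from~\cite{WZ16,ITY16,OY15}. Our time-dependent weight is modeled on the Bellman-style analysis of~\cite{CCG26}. Zhou, Huang and Wang~\cite{ZHW25} developed the multilinear approach and its $1/2$ guarantee, and Lemma~\ref{lem:half} adapts their argument. For fixed $k$, that approach could also be finished with enumeration and independent rounding; our rounding makes $B_0$ independent of $k$. Further recent results on support constraints appear in~\cite{Agg26,WWY26,CGJY26}. Individual size constraints have also been studied under bounded curvature~\cite{MO21} and in the streaming and online models~\cite{SEN25}.

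\medskip\noindent\textbf{Submodular matching.}
The guarantee of~\cite{LSV10} holds for any two matroids, and Feldman, Naor, Schwartz and Ward~\cite{FNSW11} obtained it for matchings in general graphs. Feldman and Ward~\cite{FW26} recently improved the ratio for intersections of many matroids. Random arrival processes like ours are standard in contention resolution~\cite{CVZ14,BZ22}. Rounding in short rounds is R\"odl's nibble~\cite{Rod85}, which Kahn~\cite{Kahn96} applied to fractional matchings with linear objectives. We also use continuous greedy and the convexity behind pipage rounding~\cite{CCPV11}.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:pre} fixes notation. Section~\ref{sec:local} analyzes the clock process at one edge, and Section~\ref{sec:general} derives the ratio $14/41$. Section~\ref{sec:large} proves the rounding theorem and the ratio $1/2$. Section~\ref{sec:matching} treats submodular matching, and Section~\ref{sec:concl} lists open problems.

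\section{Preliminaries}\label{sec:pre}

By the characterization of Ward and \v{Z}ivn\'y~\cite{WZ16}, a monotone function is $k$-submodular exactly when the marginal gain of labeling an element can only decrease as other elements are labeled.

\medskip\noindent\textbf{Slots and matchings.}
Give label $j$ exactly $B_j$ \emph{slots}, let $K$ be the set of all slots, and let $E=V\times K$. Budgets above $n$ are vacuous, so we may assume that $|K|$ is polynomial in $n$ and $k$. A \emph{vertex} is an element or a slot. An \emph{assignment} is a set $A\subseteq E$ with at most one edge at each element. It induces a labeling, whose value we write as $f(A)$. The feasible labelings are those induced by matchings. Throughout, $O$ is an optimal matching and $\OPT=f(O)$.

Let $M=\max_{a\in E}f(\{a\})$, so that $M\le\OPT\le nM$. We assume $M>0$. If the element of $a$ is not assigned in $A$, put $\Delta_a(A)=f(A+a)-f(A)$. Then
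\begin{equation}\label{eq:dr}
0\le\Delta_a(A')\le\Delta_a(A)\le M\qquad\text{for }A\subseteq A' .
\end{equation}
If $f$ is extendable, then it extends to a monotone submodular function on all subsets of $E$. We also call this extension $f$ and use it only in the analysis.

For $x\in\R^E$, write $x(A)=\sum_{a\in A}x_a$. The \emph{load} $x(u)$ of a vertex $u$ is the sum of $x$ over the edges at $u$. Let $\cP$ be the polytope of fractional matchings, that is, of vectors $x\ge0$ with all loads at most $1$.

\medskip\noindent\textbf{Multilinear extension.}
Let $z\ge0$ have element loads at most $1$. In the random assignment $T(z)$, each element $v$ independently takes the edge $(v,i)$ with probability $z_{vi}$, and takes no edge with probability $1-z(v)$. Put $F(z)=\E f(T(z))$. This function is affine in the entries at any single element. For edges $a,b$ at distinct elements $v,v'$,
\begin{equation}\label{eq:der}
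\partial_aF(z)=\E\,\Delta_a(T_{-v}),\qquad
-\partial_a\partial_bF(z)=\E\bigl[\Delta_a(T_{-v,v'})-\Delta_a(T_{-v,v'}+b)\bigr],
\end{equation}
where the subscripts delete elements from $T(z)$. By~\eqref{eq:dr}, both random variables lie in $[0,M]$. Hence $F$ is nondecreasing, $\nabla F$ is nonincreasing, and $F$ is concave along nonnegative directions. In particular, $F(\theta z)\ge\theta F(z)$ for $\theta\in[0,1]$.

\subsection{The clock process}

\begin{definition}[Clock process]
Let $x\in\cP$. Each edge $a$ has a Poisson clock of rate $x_a$, and each vertex $u$ has a private Poisson clock of rate $1-x(u)$. All clocks are independent. The clocks \emph{at} $u$ are its private clock and the clocks of its edges. Vertex $u$ \emph{dies} at the first time $\tau_u$ that a clock at $u$ rings. An edge is \emph{accepted} if it rings while both of its endpoints are alive. We write $S_t$ and $S_{t-}$ for the edges accepted in $[0,t]$ and in $[0,t)$, respectively.
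\end{definition}

The accepted edges form a matching, and each $\tau_u$ is exponential with mean $1$. An edge with one dead endpoint keeps ringing and can still kill its other endpoint. We describe all algorithms with exact real arithmetic.

\section{Local Analysis of the Clock Process}\label{sec:local}

This section compares, for a single edge, what the process gains from it with what the hybrid argument pays for it. Fix $x\in\cP$, let $S=S_\infty$, and put
\[
\alpha=\frac{14}{41},\qquad \lambda(t)=\frac{\alpha}{1+3t/7}.
\]
For each edge $a=(v,i)$, define the random \emph{gain} and \emph{deletion cost}
\begin{equation}\label{eq:gw}
g_a=\one[a\in S]\,\bigl(1-\lambda(\tau_v)\bigr)\Delta_a(S_{\tau_v-}),\qquad
w_a=\int_0^\infty\Delta_a\bigl(S_{\min(t,\tau_v)-}\bigr)\,\bigl(-\lambda'(t)\bigr)\,dt .
\end{equation}
The integral is a finite sum, and $0\le w_a\le M$.

\subsection{The hybrid bound}

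\begin{lemma}\label{lem:hybrid}
Almost surely, $\alpha\,\OPT\le f(S)-g(E)+w(O)$.
\end{lemma}

\begin{proof}
Fix $t$. Start from the assignment $O$ and visit the elements in nondecreasing order of $\min(t,\tau_v)$. At $v$, first delete the edge $o$ of $O$ at $v$, if there is one. Then insert the edge of $S_t$ at $v$, if there is one. When $o$ is deleted, the current assignment contains $S_{\min(t,\tau_v)-}$. By~\eqref{eq:dr}, the deletion loses at most $\Delta_o(S_{\min(t,\tau_v)-})$, and the insertion loses nothing. We end at $S_t$, so
\[
\OPT\le f(S_t)+\sum_{o=(v,i)\in O}\Delta_o\bigl(S_{\min(t,\tau_v)-}\bigr).
\]
Integrate against $-\lambda'(t)\,dt$, which has total mass $\alpha$. The first term on the right becomes $\sum_{a=(v,i)\in S}\lambda(\tau_v)\Delta_a(S_{\tau_v-})=f(S)-g(E)$, and the second becomes $w(O)$.
\end{proof}

\subsection{A stopping inequality}

\begin{lemma}\label{lem:stop}
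Consider finitely many independent Poisson clocks. Let $\rho_j\ge0$ satisfy $\sum_j\rho_j\le1$, and let $\sigma_j$ be the first ring in the $j$-th of some disjoint groups of clocks, where that group has total rate $1-\rho_j$. Put $Z_t=\sum_{j:\sigma_j\le t}\rho_j\sigma_j$. Then every stopping time $\zeta\in[0,\infty]$ of the clocks satisfies
\[
\E\left[\int_0^\zeta(1-\lambda(t))e^{-2t}\,dt+\lambda(\zeta)e^{-\zeta-Z_\zeta}\right]\ge\alpha ,
\]
where the last term is $0$ when $\zeta=\infty$.
\end{lemma}

\begin{proof}
Put $\xi=Z_t/t$ and $L=\sum_{j:\sigma_j>t}\rho_j$. Since $Z_t\le t(1-L)$, we have $0\le\xi\le1$ and $L\le1-\xi$. Define $W_0=\alpha$ and
\[
W_t=\lambda(t)e^{-2t}\Bigl(1+\frac t2-\frac{Z_t^2}{2t}\Bigr)=\lambda(t)e^{-2t}\Bigl(1+\frac t2(1-\xi^2)\Bigr).
\]
We have $1+\frac t2(1-\xi^2)\le1+t(1-\xi)\le e^{t-Z_t}$, so $W_t\le\lambda(t)e^{-t-Z_t}$. By optional stopping, it suffices to show that the bounded process $\int_0^t(1-\lambda(s))e^{-2s}ds+W_t$ is a submartingale. We compute its drift in units of $\lambda(t)e^{-2t}$, writing $\mu=-\lambda'/\lambda=3/(7+3t)$.

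The integral contributes $1/\lambda-1$. Between jumps, $W$ contributes
\[
-(2+\mu)\Bigl(1+\frac t2(1-\xi^2)\Bigr)+\frac12+\frac{\xi^2}2 .
\]
Each $j$ with $\sigma_j>t$ raises $\xi$ by $\rho_j$ at rate $1-\rho_j$. Since $\rho_j(1-\rho_j)\le1/4$, the jumps contribute
\[
-\frac t2\sum_{j:\sigma_j>t}(1-\rho_j)(2\xi\rho_j+\rho_j^2)\ge-tL\Bigl(\xi+\frac18\Bigr)\ge-t(1-\xi)\Bigl(\xi+\frac18\Bigr).
\]
Adding these and dropping the nonnegative term $(1+\mu t)\xi^2/2$ leaves
\[
\frac1\lambda-\frac52-\mu\Bigl(1+\frac t2\Bigr)-\frac{9t}8+t\Bigl(2\xi^2-\frac{7\xi}8\Bigr).
\]
Now $\frac1\lambda=\frac{41}{14}+\frac{123t}{98}$, and $\mu(1+\frac t2)\le\frac37+\frac{3t}{98}$, and $2\xi^2-\frac{7\xi}8\ge-\frac{49}{512}$. The drift is therefore at least $t\bigl(\frac{120}{98}-\frac{625}{512}\bigr)\ge0$.
\end{proof}

\subsection{Gain versus deletion cost}

\begin{proposition}\label{prop:local}
Every edge $a$ satisfies $\E g_a\ge x_a\,\E w_a$.
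\end{proposition}

\begin{proof}
Let $a=(v,i)$. Let $S'_t$ be the accepted set when all clocks at $v$ are removed, and let $S''_t$ be the accepted set when all clocks at $v$ and at $i$ are removed.

The clocks at $v$ and $i$ have total rate $2-x_a$ and are independent of $S''$. Until one of them rings, $S_t=S''_t$. Hence
\begin{equation}\label{eq:gain}
\E g_a\ge x_a\int_0^\infty(1-\lambda(t))e^{-2t}\,\E\Delta_a(S''_t)\,dt .
\end{equation}
Similarly, $\tau_v$ is independent of $S'$, and $S_t=S'_t$ for $t<\tau_v$. Hence
\begin{equation}\label{eq:cost}
\E w_a=\int_0^\infty\omega(t)\,\E\Delta_a(S'_t)\,dt,\qquad
\omega(t)=e^{-t}(\lambda(t)-\lambda'(t))=-\bigl(\lambda(t)e^{-t}\bigr)' .
\end{equation}

We compare the two integrals level by level. Fix $h\ge0$, and let $\zeta$ be the first time at which $\Delta_a(S''_t)\le h$. By~\eqref{eq:dr}, $\Delta_a(S''_t)>h$ exactly when $t<\zeta$. For each element $j\ne v$, let $\rho_j=x_{ji}$, and let $\sigma_j$ be the death time of $j$ in the process $S''$. These are first rings of disjoint groups of clocks with rates $1-\rho_j$. Define $Z$ as in Lemma~\ref{lem:stop}.

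Condition on the clocks of $S''$, and suppose that $\zeta<\infty$. With probability $e^{-Z_\zeta}$, no element $j$ with $\sigma_j\le\zeta$ has a ring of $(j,i)$ before $\sigma_j$. In that event $S''_\zeta\subseteq S'_\zeta$. Indeed, an edge $(j,l)\in S''_\zeta$ rings at time $\sigma_j$. Restoring the clocks at $i$ does not kill $j$ earlier, and it does not affect the slot $l\ne i$. So in that event $\Delta_a(S'_t)\le h$ for all $t\ge\zeta$. Therefore
\[
\Pr[\Delta_a(S'_t)>h]\le1-\E\bigl[\one[\zeta\le t]\,e^{-Z_\zeta}\bigr].
\]
Integrating against $\omega$ and applying Lemma~\ref{lem:stop} gives
\begin{align*}
\int_0^\infty\omega(t)\Pr[\Delta_a(S'_t)>h]\,dt
&\le\alpha-\E\bigl[\lambda(\zeta)e^{-\zeta-Z_\zeta}\bigr]\\
&\le\int_0^\infty(1-\lambda(t))e^{-2t}\Pr[\Delta_a(S''_t)>h]\,dt .
\end{align*}
Finally, integrate over $h$ and use~\eqref{eq:gain} and~\eqref{eq:cost}.
\end{proof}

\section{Arbitrary budgets}\label{sec:general}

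By Section~\ref{sec:local}, the clock process is good whenever $x$ collects as much deletion cost as $O$ does. These costs depend on $x$, so Algorithm~\ref{alg:general} learns $x$ by online gradient ascent.

\begin{algorithm}[H]
\caption{Clock process with learned rates}\label{alg:general}
\begin{algorithmic}[1]
\State $N\gets\lceil2n|E|/\eps^2\rceil$, \ $x^1\gets0$.
\For{$s=1,\dots,N$}
\State Run the clock process with rates $x^s$. Let $S^s$ be the matching and $w^s$ the costs~\eqref{eq:gw}.
\State Let $x^{s+1}$ be the Euclidean projection of $x^s+\frac1M\sqrt{\frac{2n}{|E|N}}\,w^s$ onto $\cP$.
\EndFor
\State \Return the best of $S^1,\dots,S^N$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:general}
For every monotone $k$-submodular function and all budgets, Algorithm~\ref{alg:general} runs in time polynomial in $n$, $k$ and $1/\eps$, and returns a feasible solution of expected value at least $(14/41-\eps)\OPT$.
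\end{theorem}

\begin{proof}
We use the regret bound for projected gradient ascent~\cite{Zin03}. On a compact convex set of diameter at most $D$, with arbitrary vectors $w^s$ of norm at most $G$ and step size $D/(G\sqrt N)$, every point $x^*$ of the set satisfies $\sum_{s\le N}\langle w^s,x^*-x^s\rangle\le DG\sqrt N$. Here $D=\sqrt{2n}$ and $G=M\sqrt{|E|}$, so $DG\sqrt N\le\eps MN$.

Conditioned on $x^s$, Lemma~\ref{lem:hybrid} and Proposition~\ref{prop:local} give
\[
\alpha\,\OPT\le\E f(S^s)+\E\langle w^s,\one_O-x^s\rangle .
\]
Averaging over $s$ yields $\alpha\,\OPT\le\E\max_sf(S^s)+\eps M$. Each iteration uses $O(n|E|)$ value queries and solves one convex quadratic program.
\end{proof}

\section{Large budgets and fixed \texorpdfstring{$k$}{k}}\label{sec:large}

This section proves a rounding theorem and combines it with a capped version of continuous greedy. Both tools are used again in Section~\ref{sec:matching}.

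\begin{theorem}\label{thm:round}
For every $\eps\in(0,1)$ there is $\eta(\eps)\in(0,1]$ with the following property. Given $x\in\cP$ with all entries at most $\eta(\eps)$, one can sample in polynomial time, without querying $f$, a matching $S$ with $\E f(S)\ge(1-\eps)F(x)$.
\end{theorem}

\begin{theorem}\label{thm:large}
For every $\eps>0$ there is $B_0(\eps)$, independent of $n$ and $k$, such that monotone $k$-submodular maximization has a polynomial-time randomized $(1/2-\eps)$-approximation whenever all budgets are at least $B_0(\eps)$. For fixed $k$, the same holds for arbitrary budgets.
\end{theorem}

\subsection{Rounding spread fractional matchings}

Put $\gamma=\eps/6$, $R=\lceil\gamma^{-1}\ln(1/\gamma)\rceil$ and $\sigma=\gamma/R$. We choose $\eta=\eta(\eps)$ at the end of the proof, and write $\eta'=e^{R\gamma}\eta$.

\begin{algorithm}[H]
\caption{Rounding in short rounds}\label{alg:round}
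\begin{algorithmic}[1]
\State $S\gets\emptyset$, \ $y\gets(1-\gamma)x$.
\For{$r=1,\dots,R$}
\State Run a fresh clock process with rates $y$ for time $\gamma$, adding accepted edges to $S$.
\State Multiply $y$ by $e^\gamma$, and set it to zero on all edges at vertices that died.
\State Call $u$ \emph{overloaded} if $y(u)>1-\gamma+r\sigma$. Set $y$ to zero at all overloaded vertices.
\EndFor
\State \Return $S$.
\end{algorithmic}
\end{algorithm}

At the start of round $r$, all loads of $y$ are at most $1-\gamma+(r-1)\sigma$, all entries are at most $\eta'$, and $y$ vanishes at matched vertices. Thus the algorithm is well defined and $S$ is a matching.

For the analysis, consider time $t\in[0,\gamma]$ within a round. Let $q$ equal $e^ty$ on edges with both endpoints alive, and zero elsewhere. Let $z$ be $q$ plus a mass $e^\tau$ on every edge of $S$, where $\tau\in[0,\gamma]$ is the time within its own round at which that edge was accepted. At the end of a round, $q$ equals the vector $y$ computed in line~4. Define the potential
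\[
\Psi(z)=\frac1\gamma\int_{1-3\gamma}^{1-2\gamma}F(\theta z)\,d\theta .
\]
All loads of $z$ are at most $e^\gamma$, and for $\theta$ in this range
\begin{equation}\label{eq:room}
\theta e^\gamma\le1-\gamma .
\end{equation}

\begin{lemma}\label{lem:within}
Let $\kappa=2e^{1/\gamma}/\gamma$. Conditioned on the start of a round, $\E\Psi(z(t))\ge e^{-\kappa\eta't}\Psi(z(0))$ for $0\le t\le\gamma$.
\end{lemma}

\begin{proof}
Fix $\theta$ and put $G(z)=F(\theta z)$. For a vertex $u$, let $q^u$ be the restriction of $q$ to the edges at $u$, and let $c_u=G(z)-G(z-q^u)$. For an element $v$ we have $c_v=\langle q^v,\nabla G(z)\rangle$, because $G$ is affine in the entries at $v$. For an element $v$ and a slot $i$, put
\[
I(v,i)=\langle q^v,\nabla G(z-q^i)-\nabla G(z)\rangle\ge0 .
\]
The drift of $G(z)$ has three parts.

\emph{Growth.} The growth of $q$ contributes $\langle q,\nabla G(z)\rangle=\sum_vc_v$.

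\emph{Deaths.} A vertex $u$ that dies alone loses $c_u$. When $a=(v,i)$ is accepted, both endpoints die. Let $z^a$ be $z$ with the entries of $q$ at $v$ and at $i$ removed. Then
\[
G(z)-G(z^a)\le c_i+\langle q^v,\nabla G(z-q^i)\rangle=c_i+c_v+I(v,i).
\]
Every living vertex dies at rate exactly $1$, and $a$ is accepted at rate at most $\eta'$. So deaths contribute at least $-\sum_vc_v-\sum_ic_i-\eta'\sum_{v,i}I(v,i)$.

\emph{Insertions.} An edge $a=(v,i)$ is accepted at rate $e^{-t}q_a$. Its new mass adds $e^t\partial_aG(z^a)$, which is at least $e^t\partial_aG(z-q^i)$. By concavity along $q^i$, insertions contribute at least $\sum_i\langle q^i,\nabla G(z-q^i)\rangle\ge\sum_ic_i$.

The total drift is thus at least $-\eta'\sum_{v,i}I(v,i)$. To bound this sum, write
\[
I(v,i)=-\int_0^1(q^v)^{\top}\nabla^2G(z-sq^i)\,q^i\,ds .
\]
Compare the laws of $T(\theta(z-sq^i))$ and $T(\theta z)$. At an element $j$, only the outcome ``no edge'' becomes more likely. By~\eqref{eq:room}, its probability grows by a factor of at most $1+\theta q_{ji}/\gamma$. The product of these factors is at most $e^{1/\gamma}$. By~\eqref{eq:der}, each entry of $-\nabla^2G$ is the expectation of a nonnegative variable, so $-\nabla^2G(z-sq^i)\le-e^{1/\gamma}\nabla^2G(z)$ entrywise. With $\varphi(\theta)=F(\theta z)$ and $q\le z$, this gives
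\[
\sum_{v,i}I(v,i)\le-e^{1/\gamma}z^{\top}\nabla^2G(z)\,z=-e^{1/\gamma}\theta^2\varphi''(\theta).
\]
The function $\varphi$ is concave and nondecreasing, $\varphi(0)=0$, and $1-3\gamma\ge1/2$. Hence
\[
\frac1\gamma\int_{1-3\gamma}^{1-2\gamma}-\theta^2\varphi''(\theta)\,d\theta\le\frac{\varphi'(1-3\gamma)}\gamma\le\frac{2\varphi(1-3\gamma)}\gamma\le\frac{2\Psi(z)}\gamma .
\]
So the drift of $\Psi(z)$ is at least $-\kappa\eta'\Psi(z)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:prune}
Suppose that $6\eta'\le\sigma$. Conditioned on the start of a round, removing the overloaded vertices decreases $\E\Psi$ by at most $(16\eta'/\sigma^2)\,\E\Psi(z(\gamma))$.
\end{lemma}

\begin{proof}
Let $y$ be the rates of the round, and let $q$ and $z$ be taken at time $\gamma$. Fix $\theta$, define $G$ as before, and order the edges arbitrarily. Let $q_{<a}$ and $q_{\le a}$ be the corresponding restrictions of $q$, and put $d_a=G(q_{\le a})-G(q_{<a})$. Then $\sum_ad_a=G(q)\le G(z)$. Since $\nabla G$ is nonincreasing, removing the entries of $q$ on a set $D$ of edges decreases $G(z)$ by at most $\sum_{a\in D}d_a$. It therefore suffices to prove
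\begin{equation}\label{eq:prune}
\E\bigl[d_a\,\one[a\text{ has an overloaded endpoint}]\bigr]\le\frac{16\eta'}{\sigma^2}\,\E d_a .
\end{equation}

Condition on both endpoints of $a=(v,i)$ surviving, since otherwise $d_a=0$. Each slot $l\ne i$ then survives with probability $e^{-\gamma(1-y_{vl})}$. These events are independent, because they involve disjoint sets of clocks. So $q(v)$ has mean at most $2\eta'+e^{\gamma\eta'}y(v)\le y(v)+3\eta'$ and variance at most $2\eta'$. By Chebyshev's inequality, $v$ is overloaded with probability at most $2\eta'/(\sigma/2)^2=8\eta'/\sigma^2$. The same holds for $i$.

Under this conditioning, the remaining clocks are independent, and additional rings can only decrease $q$. So the overload indicator is nonincreasing in the set of clocks that ring, while $d_a=e^\gamma y_a\,\partial_aG(q_{<a})$ is nondecreasing. By Harris's inequality~\cite{Har60}, two such functions of independent variables have nonpositive covariance. This proves~\eqref{eq:prune}.
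\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Choose $\eta$ so small that $6\eta'\le\sigma$, $16\eta'\le\sigma^2$, and
\[
(1-16\eta'/\sigma^2)^Re^{-\kappa\eta'R\gamma}\ge1-\gamma .
\]
This choice depends only on $\eps$. Initially $\Psi(z)\ge F((1-3\gamma)(1-\gamma)x)\ge(1-4\gamma)F(x)$. By Lemmas~\ref{lem:within} and~\ref{lem:prune}, $\E\Psi(z)\ge(1-5\gamma)F(x)$ throughout the algorithm.

At any moment, let $\hat y=e^{-t}q$ be the vector of acceptance rates. By~\eqref{eq:room}, $\theta z\le\one_S+\hat y$, and so
\[
\Psi(z)\le F(\one_S+\hat y)\le f(S)+\sum_a\hat y_a\Delta_a(S).
\]
The last sum is the drift of $f(S)$. Let $m(s)$ be the expectation of $f(S)$ after total time $s$. Then $m+m'\ge(1-5\gamma)F(x)$, and hence
\[
m(R\gamma)\ge(1-e^{-R\gamma})(1-5\gamma)F(x)\ge(1-6\gamma)F(x).\qedhere
\]
\end{proof}

\subsection{Capped continuous greedy}

\begin{algorithm}[H]
\caption{Continuous greedy with cap $\eta$ and accuracy $\eps$}\label{alg:cg}
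\begin{algorithmic}[1]
\State $N\gets\lceil n^2/\eps\rceil$, \ $x^0\gets0$.
\For{$t=0,\dots,N-1$}
\State Estimate $\nabla F(x^t)$ by a vector $g^t\in[0,M]^E$, sampling from~\eqref{eq:der}.
\State Let $d^t$ attain $\nu_t=\max\{\langle g^t,d\rangle:d\in\cP,\ d_a\le\eta\text{ for all }a\}$.
\State Let $(p^t,\pi^t)$ be an optimal dual solution, and set $x^{t+1}\gets x^t+d^t/N$.
\EndFor
\State \Return $x^N$ and $\pi^0,\dots,\pi^{N-1}$.
\end{algorithmic}
\end{algorithm}

The output $x^N$ lies in $\cP$ and has entries at most $\eta$. The dual variables are nonnegative and satisfy
\begin{equation}\label{eq:dual}
p^t_v+p^t_i+\pi^t_{vi}\ge g^t_{vi},\qquad\nu_t=\sum_up^t_u+\eta\,\pi^t(E).
\end{equation}
Call a run \emph{accurate} if every coordinate of every estimate has error at most $\eps M/n$. By Hoeffding's inequality, polynomially many samples make the run accurate except with any prescribed constant probability. The entries of $\nabla^2F$ are at least $-M$, and $d^t(E)\le n$. So an accurate run satisfies
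\begin{equation}\label{eq:step}
N\bigl(F(x^{t+1})-F(x^t)\bigr)\ge\nu_t-\eps M-\frac{n^2M}{2N}\ge\nu_t-2\eps M .
\end{equation}

\begin{lemma}\label{lem:half}
If all budgets are at least $1/\eta$, then an accurate run has $F(x^N)\ge(1/2-2\eps)\OPT$.
\end{lemma}

\begin{proof}
For each element that receives label $j$ in $O$, put mass $1/B_j$ on each of its edges to the slots of $j$. The resulting $x^*$ lies in $\cP$, has entries at most $\eta$, and satisfies $F(x^*)=\OPT$. Let $h^t=x^t+(1-t/N)x^*\in\cP$. For $t<N$ we have $h^{t+1}\ge h^t-x^*/N\ge x^t$, so
\[
F(h^t)-F(h^{t+1})\le\frac{\langle\nabla F(x^t),x^*\rangle}N\le\frac{\nu_t+\eps M}N .
\]
Summing and using~\eqref{eq:step} gives $\OPT-F(x^N)\le F(x^N)+3\eps M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:large}}

Let $\eps'=\min\{\eps,1\}/4$, $\eta=\eta(\eps')$ and $B_0=\lceil1/\eta\rceil$. Truncate each budget to at most $\max\{n,B_0\}$. Run Algorithm~\ref{alg:cg} with accuracy $\eps'$ and failure probability $\eps'$, and round its output by Theorem~\ref{thm:round}. By Lemma~\ref{lem:half}, the expected value is at least $(1-\eps')^2(1/2-2\eps')\OPT\ge(1/2-\eps)\OPT$.

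For fixed $k$, enumerate all feasible ways of using the labels whose budgets are below $B_0$. There are at most $(n+1)^{kB_0}$ of them. For each such assignment $Q$, apply the algorithm above to $A\mapsto f(Q\cup A)-f(Q)$ on the remaining elements and labels. This function still satisfies~\eqref{eq:dr}. When $Q$ is the corresponding part of $O$, the expected total value is at least $f(Q)+(1/2-\eps)(\OPT-f(Q))$. \qed

\section{Beyond 1/2 for submodular bipartite matching}\label{sec:matching}

In this section $f$ is extendable. For a set function $g$, write $g(A\mid C)=g(A\cup C)-g(C)$. Fix the constants
\[
\eta=\eta(1/20),\qquad J=\lceil80/\eta\rceil,\qquad\ell=80J,
\]
and the tolerance $\tau=M/(80nJ)$.

For matchings $S$ and $A$, let $N_S(A)$ be the set of edges of $S$ that share a vertex with $A$. Call $S$ \emph{locally optimal} for $g$ if
\[
g\bigl((S\setminus N_S(A))\cup A\bigr)\le g(S)+\tau\qquad\text{for every matching }A\text{ with }|A|\le2\ell .
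\]

\begin{algorithm}[H]
\caption{Spread or overlap}\label{alg:matching}
\begin{algorithmic}[1]
\State Run Algorithm~\ref{alg:cg} with cap $\eta$, accuracy $10^{-3}$ and failure probability $1/(160J)$.
\State Round $x^N$ by Algorithm~\ref{alg:round} with $\eps=1/20$.
\For{each $\pi\in\{\pi^0,\dots,\pi^{N-1}\}$}
\For{$r=1,\dots,J$}
\State $U_r\gets E\setminus(S_1\cup\dots\cup S_{r-1})$.
\State By local search, find $S_r$ locally optimal for $g_r(A)=f(A)+\frac2J\pi(A\cap U_r)$.
\EndFor
\EndFor
\State \Return the best matching found, measured by $f$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:matching}
For every extendable function and all budgets, Algorithm~\ref{alg:matching} runs in polynomial time and returns a feasible solution of expected value at least $(1/2+\delta)\OPT$, where $\delta=1/(160J)$. In particular, this holds for monotone submodular maximization over the matchings of any simple bipartite graph.
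\end{theorem}

\subsection{The dual variables locate part of the optimum}

Order the edges of $O$ arbitrarily, and put $m_o=f(\{o\}\mid O_{<o})$. Then $m(O)=\OPT$, and $f(A)\ge m(A)$ for every $A\subseteq O$ by submodularity. For $\pi\in\R^E_{\ge0}$, define
\[
\cov(\pi)=\sum_{o\in O}\min\{m_o,\pi_o\}\le\OPT .
\]

\begin{lemma}\label{lem:dich}
In an accurate run, either $F(x^N)\ge0.56\,\OPT$, or some $\pi=\pi^t$ satisfies
\begin{equation}\label{eq:good}
\cov(\pi)\ge\OPT/10\qquad\text{and}\qquad\pi(E)\le\OPT/\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $\eps=10^{-3}$ and $T=T(x^t)$. By monotonicity,
\[
\OPT-f(T)\le\sum_{o\in O}f(\{o\}\mid T\cup O_{<o}).
\]
The term for $o=(v,i)$ is at most $m_o$, and it is also at most $\Delta_o(T_{-v})$. Take expectations, and use~\eqref{eq:der}, \eqref{eq:dual} and the fact that $O$ is a matching:
\begin{align*}
\OPT-F(x^t)&\le\sum_{o\in O}\min\{m_o,g^t_o\}+\eps M\\
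&\le\sum_up^t_u+\cov(\pi^t)+\eps M
=\nu_t+\cov(\pi^t)-\eta\,\pi^t(E)+\eps M .
\end{align*}
If $\cov(\pi^t)-\eta\,\pi^t(E)\ge\OPT/10$ for some $t$, then~\eqref{eq:good} holds for that $t$. Otherwise, \eqref{eq:step} gives, for every $t$,
\[
N\bigl(F(x^{t+1})-F(x^t)\bigr)\ge(0.9-3\eps)\OPT-F(x^t).
\]
Hence $F(x^N)\ge(1-1/e)\cdot0.897\,\OPT\ge0.56\,\OPT$.
\end{proof}

\subsection{Local search with a vanishing bonus}

The next lemma is the local-search inequality of~\cite{LSV10}, specialized to matchings. The term $g(S\cap O)$ is essential for us, so we include a proof.

\begin{lemma}\label{lem:ls}
Let $g:2^E\to\R_{\ge0}$ be monotone and submodular, and let $S$ be locally optimal for $g$. Then
\[
(1-1/\ell)\,g(O)+g(S\cap O)\le2g(S)+n\tau .
\]
\end{lemma}

\begin{proof}
The components of $S\triangle O$ are alternating paths and cycles. If a component has at most $\ell$ edges of $O$, these edges form one group. In any other component, number the edges of $O$ consecutively and discard those in a uniformly random residue class modulo $\ell$. Each maximal run of remaining edges forms a group, where runs in a cycle may wrap around.

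This gives at most $n$ groups $A_j$, each of size at most $2\ell$. The sets $N_j=N_S(A_j)$ are disjoint subsets of $S\setminus O$. By local optimality and submodularity,
\[
g(A_j\mid S)\le g(A_j\mid S\setminus N_j)\le g(N_j\mid S\setminus N_j)+\tau .
\]
Submodularity and monotonicity also give
\[
\sum_jg(A_j\mid S)\ge g\Bigl(\bigcup_jA_j\Bigm|S\Bigr),\qquad\sum_jg(N_j\mid S\setminus N_j)\le g(S)-g(S\cap O).
\]
Each edge of $O\setminus S$ is kept with probability at least $1-1/\ell$. Bounding its contribution from below by its marginal in a fixed order of $O\setminus S$ shows that $\E\,g(\bigcup_jA_j\mid S)\ge(1-1/\ell)\,g(O\mid S)$. Therefore
\[
(1-1/\ell)\bigl(g(O)-g(S)\bigr)\le g(S)-g(S\cap O)+n\tau ,
\]
which implies the lemma.
\end{proof}

\begin{lemma}\label{lem:bonus}
If $\pi$ satisfies~\eqref{eq:good}, then its local optima satisfy $\max_rf(S_r)\ge\bigl(\frac12+\frac1{80J}\bigr)\OPT$.
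\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ls} to each $g_r$ and sum over $r$. The sets $S_r\cap U_r$ are disjoint, and $2(1-1/\ell)\ge1$. Hence
\[
J\Bigl(1-\frac1\ell\Bigr)\OPT+\sum_{r=1}^J\Bigl(\frac{\pi(O\cap U_r)}J+m(S_r\cap O)\Bigr)\le2\sum_{r=1}^Jf(S_r)+\frac4J\pi(E)+Jn\tau .
\]
Consider an edge $o\in O$. If it lies in some $S_r$, it contributes at least $m_o$ to the sum on the left. Otherwise it lies in every $U_r$ and contributes $\pi_o$. So that sum is at least $\cov(\pi)\ge\OPT/10$. Moreover, $\frac4J\pi(E)\le\OPT/20$. Dividing by $J$ gives
\[
2\max_rf(S_r)\ge\Bigl(1-\frac1{80J}+\frac1{20J}-\frac1{80J}\Bigr)\OPT=\Bigl(1+\frac1{40J}\Bigr)\OPT .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:matching}}

Condition on an accurate run of Algorithm~\ref{alg:cg}. In the first case of Lemma~\ref{lem:dich}, Theorem~\ref{thm:round} gives expected value at least $0.95\cdot0.56\,\OPT>0.53\,\OPT$. In the second case, Lemma~\ref{lem:bonus} applies. In both cases the conditional expected value is at least $(1/2+2\delta)\OPT$. The run is accurate with probability at least $1-\delta$, and $(1-\delta)(1/2+2\delta)\ge1/2+\delta$.

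For the running time, \eqref{eq:dual} gives $\pi^t(E)\le\nu_t/\eta\le nM/\eta$. So every $g_r$ is $O(nM)$ on matchings. Each improving step gains more than $\tau$, so each local search makes $O(n^2)$ steps. Each step examines $O(|E|^{2\ell})$ candidates, and $\ell$ is an absolute constant. \qed

\section{Conclusions and future directions}\label{sec:concl}

We showed that the greedy ratio $1/3$ for individual size constraints and the local-search ratio $1/2$ for submodular bipartite matching can both be exceeded. For fixed $k$ or large budgets, individual size constraints admit the same asymptotic ratio $1/2$ as the unconstrained problem.

Three questions remain. First, when $k$ is part of the input and budgets are small, the gap between $14/41$ and $1/2$ is open. Second, can $1/2$ be exceeded for non-bipartite graphs, for multigraphs, or for two arbitrary matroids? Our rounding uses bipartiteness, and it needs small mass on each \emph{pair of vertices}, which capping parallel edges does not provide. Third, every argument here uses monotonicity. It would be interesting to combine the clock process with the Top-2 rule of~\cite{CCG26} to handle non-monotone objectives.

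\end{document}
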